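\documentclass[11pt, a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{ex*}{Example}
\newtheorem*{rem*}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\simp}{\mathrm{simp}}
\newcommand{\st}{\mathrm{st}}
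\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\title{Cohomological Integrality over the Integers\\ and Non-Commutative Hilbert Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the integral Cohomological Hall algebra of a symmetric quiver is a free divided power algebra on explicit monomials in Chern classes, and that the same is true for the integral cohomology of its non-commutative Hilbert schemes. After inverting the greatest common divisor of the dimension vector, we identify the generators with the integral intersection cohomology of quiver moduli, tensored with a polynomial ring in one variable. The proof also shows that the intersection cohomology of the moduli space of semi-stable vector bundles on a curve has $p$-torsion only if $p$ divides both the rank and the degree.
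\end{abstract}

\section*{Introduction}

By the work of Grojnowski \cite{Gro} and Nakajima \cite{Nak}, the rational cohomology groups of the Hilbert schemes of points on a surface form a Fock space. In search of a non-commutative counterpart, Franzen \cite{Fra16} studied the varieties of left ideals of finite codimension in a free algebra. He found a basis of their Chow groups which consists of monomials in Chern classes, and he presented the sum of the rational Chow groups as a quotient of the Cohomological Hall algebra (CoHa) of Kontsevich and Soibelman \cite{KS}.

With rational coefficients, the picture is now quite complete. Efimov \cite{Efi} proved the conjecture of Kontsevich and Soibelman that the CoHa of a symmetric quiver is free super-commutative. Meinhardt and Reineke \cite{MeR} and Davison and Meinhardt \cite{DaM} identified its generators in terms of the intersection cohomology of quiver moduli. These statements are known as \emph{cohomological integrality}. Mozgovoy and Reineke \cite{MoR} computed the intersection Betti numbers of moduli of vector bundles on curves along the same lines. Dotsenko and Mozgovoy \cite{DoM} recognized the dual of the CoHa as a free vertex algebra. However, the CoHa and all the cohomology groups involved are defined over $\Z$, and neither the decomposition theorem nor the Milnor--Moore theorem is available there. Indeed, the statements fail verbatim: the CoHa of the one-loop quiver is not a polynomial ring over $\Z$, and the intersection cohomology of quiver moduli can have torsion in odd degree. The purpose of this paper is to find and prove their integral forms.

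There are two main results. The first, Theorem \ref{thm_free}, says that the integral CoHa of any symmetric quiver is a \emph{free divided power algebra}. Its generators are Chern monomials which are read off from Lyndon words. This includes Efimov's freeness theorem, with an elementary proof, and it determines the CoHa in every characteristic. The integral cohomology of the non-commutative Hilbert schemes is the free divided power algebra on an explicit subset of the generators (Theorem \ref{thm_fock}). It is thus an integral Fock space, and Franzen's basis reappears as the set of leading terms of the Fock basis. The divided powers are visible in geometry, as torsion classes in the Chow ring of the stack of simple representations (Proposition \ref{prop_simple}).

The second, Theorem \ref{thm_IH}, concerns quiver moduli for generic stability conditions and moduli spaces of semi-stable bundles on curves. Let $g$ be the greatest common divisor of the entries of the dimension vector, or of rank and degree. We prove that the intersection cohomology with coefficients in $\Z[1/g]$ is torsion-free. For $g=1$, the moduli spaces are smooth, and for bundles this is a theorem of Atiyah and Bott \cite{AB}. The two results combine to Theorem \ref{thm_integrality}: over $\Z[1/g]$, the group of generators of the CoHa is the intersection cohomology of the moduli space, tensored with a polynomial ring in one variable. For loop quivers, we show that every prime factor of $g$ does occur as a torsion prime. We do not determine the torsion at these primes in general, and we do not treat quivers with potential.

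Several ideas come from earlier work. Lyndon words were used to count Donaldson--Thomas invariants by Reineke \cite{Rei12} and by Dotsenko, Feigin and Reineke \cite{DFR}. The linear forms of Subsection \ref{sub_exp} correspond to monomials in the vertex algebra of \cite{DoM}, and our admissible words are of the same kind as Roitman's basis of a free vertex algebra \cite{Roi}. Arguing with leading words in a shuffle algebra is familiar from quantum groups (cf.\ \cite{Lec}). Bases of Chern monomials for the non-commutative Hilbert schemes of arbitrary quivers are due to Franzen and Mozgovoy \cite{FM}, and the rational Chow groups of the simple locus were determined by Franzen and Reineke \cite{FR}. The dimension estimate in Lemma \ref{lem_small} is the virtual smallness of \cite{MeR, MoR}. We use it to replace the decomposition theorem by the invertibility of one intersection number, in the spirit of \cite{JMW}.

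Section 1 fixes the notation and states the results that we quote. In Section 2, we expand elements of the CoHa into series of words and prove the freeness theorem. Section 3 applies it to non-commutative Hilbert schemes and to simple representations. Section 4 deals with intersection cohomology.

\section{Terminology and facts}

All varieties are complex. Chow groups and cohomology groups have integer coefficients unless indicated otherwise.

\subsection{Notation}

Let $Q$ be a finite quiver with vertex set $I$ and with $a_{ij}$ arrows from $i$ to $j$. Put $\chi_{ij}=\delta_{ij}-a_{ij}$, so that the Euler form is $\chi(d,e)=\sum_{i,j}\chi_{ij}d_ie_j$. Until Section 4, we assume that $Q$ is \textbf{symmetric}, i.e.\ $a_{ij}=a_{ji}$. For a dimension vector $d$, let $R_d$ be the vector space of representations of $Q$, with its action of $G_d=\prod_i \mathrm{Gl}_{d_i}$. Let $R_d^{\simp}$ be the open subset of simple representations and $M_d=R_d/\!/G_d$ the affine quotient. We have
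$$
\HH_d:=A^*_{G_d}(R_d)=H^{2*}_{G_d}(R_d)=\Z[c_{i,r}\mid i\in I,\ 1\le r\le d_i],
$$
where $c_{i,r}$ is the $r$-th elementary symmetric function in variables $x_{i,1},\ldots,x_{i,d_i}$. We say that $x_{i,r}$ has \textbf{color} $i$. The degree of an element of $\HH_d$ is its degree as a polynomial in these variables.

The \textbf{CoHa} is $\HH=\bigoplus_d\HH_d$. The product $\HH_e\otimes\HH_{d-e}\to\HH_d$ is the push-forward along the proper map to $R_d$ from the variety of representations equipped with a subrepresentation of dimension vector $e$. By \cite[Thm.\ 2]{KS}, it is given by
\begin{equation}\label{eq_shuffle}
f*h=\sum f(X')\,h(X'')\prod_{x\in X'}\prod_{y\in X''}(y-x)^{-\chi(x,y)}.
\end{equation}
The sum ranges over the decompositions $X'\sqcup X''$ of the set of variables in which $X'$ has $e_i$ elements of color $i$, and $\chi(x,y)=\chi_{ij}$ for variables of colors $i$ and $j$. The formula holds over $\Z$ because $\HH$ is torsion-free. It shows that $h*f=(-1)^{\chi(d,e)}f*h$ for $f\in\HH_d$ and $h\in\HH_e$. The cup product in $\HH_d$ is denoted by juxtaposition.

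For $n\in\Z_{\ge0}^I$, the \textbf{non-commutative Hilbert scheme} $\Hilb_{d,n}$ parametrizes representations $E$ of dimension vector $d$, together with $n_i$ vectors in each $E_i$ which jointly generate $E$. It is smooth and carries universal bundles $\cU_i$. Put $\cA_d=A^*(\Hilb_{d,n})$ and $\cA=\bigoplus_d\cA_d$. As $\Hilb_{d,n}$ is open in a vector bundle over $[R_d/G_d]$, there is a surjection $j^*:\HH\to\cA$ which sends $c_{i,r}$ to $c_r(\cU_i)$. Write $\eu_d=\prod_{i,r}x_{i,r}^{n_i}$.

\begin{thm}[{\cite{Rei05, ER}; \cite{Fra16, Fra18}}]\label{thm_known}
The variety $\Hilb_{d,n}$ has a cell decomposition, so $\cA_d=H^*(\Hilb_{d,n})$ is a free abelian group. The kernel of $j^*\otimes\Q$ is spanned by the products $f*(\eu_e\,h)$ with $f\in\HH$, $h\in\HH_e$ and $e\neq0$.
\end{thm}

The following result is needed only for a count of ranks in Theorem \ref{thm_integrality}. Call $d$, and every element of $\HH_d$, \textbf{even} or \textbf{odd} according to the parity of $\chi(d,d)$.

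\begin{thm}[{\cite{MeR}, \cite[Thm.\ A]{DaM}}]\label{thm_DM}
As a bigraded vector space, $\HH\otimes\Q$ is isomorphic to the free super-commutative algebra on $\bigoplus_d \IH^*(M_d;\Q)\otimes\Q[\sigma]$, the sum ranging over all $d$ with $R_d^{\simp}\ne\emptyset$. Here, an element of degree $k$ of $\HH_d$ has bidegree $(d,2k+\chi(d,d))$, and $\IH^l\otimes\sigma^k$ has bidegree $(d,l+2k+\chi(d,d))$.
\end{thm}

\subsection{Divided powers}

Let $d\ne0$ be even and $f\in\HH_d$. Then $\gamma_a(f):=f^{*a}/a!$ lies in $\HH_{ad}$. Indeed, the summands in the iterate of \eqref{eq_shuffle} do not change when the $a$ blocks of variables are permuted. So $\gamma_a(f)$ is a rational polynomial which becomes integral when multiplied by a product of differences of variables, and Gauss' lemma applies. For odd $f$, we have $f*f=0$, and we only use $\gamma_0(f)=1$ and $\gamma_1(f)=f$.

\begin{defn*}
Let $(f_v)$ be a totally ordered family of homogeneous elements with non-zero dimension vectors. A \textbf{divided monomial} is a finite ordered $*$-product of elements $\gamma_{a_v}(f_v)$, one for each $v$, where $a_v\le1$ if $f_v$ is odd. We call $\HH$ (or a torsion-free quotient algebra of it) the \textbf{free divided power algebra} on $(f_v)$ if the divided monomials form a $\Z$-basis.
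\end{defn*}

In that case, the algebra is the tensor product, with the sign rule $(-1)^{\chi(d,e)}$, of one divided power algebra for each even generator and one exterior algebra for each odd generator. The sign twist of \cite[Subsect.\ 2.6]{KS} turns this sign rule into the usual one for superalgebras.

\subsection{Words}

A \textbf{letter} is a pair $(i,k)\in I\times\Z$ of a color and an exponent. We fix a total order on the letters such that
\begin{itemize}
\item[(O1)] $(i,k)<(i,k+1)$ for all $i$ and $k$,
\item[(O2)] the letters with $k<0$ precede those with $k\ge0$, and
\item[(O3)] the letters with $k<n_i$ precede those with $k\ge n_i$.
\end{itemize}
For instance, sort first by the three ranges $k<0$, $0\le k<n_i$ and $k\ge n_i$, then by $k$, and then by $i$. Condition (O3) is irrelevant in Section 2. The dimension vector of a word counts its letters of each color, and the word is even or odd if this vector is. Words of equal length are compared lexicographically.

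A non-empty word is \textbf{Lyndon} if it is strictly larger than all its non-trivial rotations. This is the usual notion for the opposite order of the alphabet. The first letter of a Lyndon word is its largest one. The rule $\ell\prec\ell'\Leftrightarrow\ell\ell'<\ell'\ell$ is a total order on Lyndon words, along which the first letter increases weakly.

\begin{thm}[{Chen--Fox--Lyndon, Radford; \cite[Thms.\ 5.1 and 6.1]{Reu}}]\label{thm_radford}
Every word has a unique factorization $w=\ell_1^{b_1}\cdots\ell_t^{b_t}$ into Lyndon words $\ell_1\prec\cdots\prec\ell_t$. Every shuffle of these $b_1+\cdots+b_t$ factors yields a word $\ge w$. Exactly $b_1!\cdots b_t!$ shuffles yield $w$, namely those which permute equal factors as blocks.
\end{thm}

\begin{defn*}
A word $w=(i_1,k_1)\cdots(i_N,k_N)$ is \textbf{admissible} if
\begin{equation}\label{eq_adm}
(i_r,k_r)\ \le\ \Big(i_s,\ k_s-\sum_{r\le t<s}\chi_{i_ti_s}\Big)\qquad\text{for all } r<s.
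\end{equation}
It is \textbf{good} if it is admissible and $k_1\ge0$, or if it is empty. A \textbf{generating word} is a good word which is either Lyndon or the square $\ell\ell$ of an odd Lyndon word. A word is \textbf{bounded} if $k_s<n_{i_s}$ for all $s$.
\end{defn*}

Note that every contiguous subword of an admissible word is admissible.

\begin{ex*}
For the $m$-loop quiver, letters are integers, and a word is good if $k_1\ge0$ and $k_{s+1}\ge k_s-(m-1)$ for all $s$. We will follow the case $m=2$, $n=1$, which is also the example of \cite{Fra16}. The bounded good words of length three are
$$
(0,-1,-2),\quad(0,-1,-1),\quad(0,-1,0),\quad(0,0,-1),\quad(0,0,0).
$$
The first, second and fourth are generating. The shorter bounded generating words are $(0)$, $(0,-1)$ and the square $(0,0)$.
\end{ex*}

\section{Free generators of the integral CoHa}

A \textbf{weight} $\lambda$ of size $d$ is a collection of sequences of integers $\lambda^i_1\le\cdots\le\lambda^i_{d_i}$, one for each color $i$. We call these integers the parts of $\lambda$. With $\lambda^i_0=0$, put
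$$
c_\lambda=\prod_{i\in I}\prod_{r=1}^{d_i}c_{i,d_i-r+1}^{\,\lambda^i_r-\lambda^i_{r-1}}.
$$
This is a symmetric Laurent polynomial. The weights with non-negative parts give each monomial in the $c_{i,r}$ exactly once. To a word $w=(i_1,k_1)\cdots(i_N,k_N)$, we attach the weight $\lambda(w)$ which has, for each $s$, the part
$$
\lambda_s(w)=k_s-\sum_{t<s}\chi_{i_ti_s}
$$
in color $i_s$. We abbreviate $c_w=c_{\lambda(w)}$. This section proves the following:

\begin{thm}\label{thm_free}
For every symmetric quiver, $\HH$ is the free divided power algebra over $\Z$ on the Chern monomials $c_v$, where $v$ ranges over the generating words.
\end{thm}

\subsection{An expansion into words}\label{sub_exp}

Let $w=(i_1,k_1)\cdots(i_N,k_N)$ have dimension vector $d$. Name the variables $z_1,\ldots,z_N$ in such a way that $z_s$ has color $i_s$. For a Laurent polynomial $f$ which is symmetric in the variables of each color, define $\langle w,f\rangle$ as the coefficient of $z_1^{k_1}\cdots z_N^{k_N}$ in
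\begin{equation}\label{eq_exp}
f(z_1,\ldots,z_N)\prod_{r<s}(z_s-z_r)^{\chi_{i_ri_s}},
\end{equation}
where $(z_s-z_r)^a=z_s^a(1-z_r/z_s)^a$ is expanded in non-negative powers of $z_r/z_s$. For $f\in\HH_d$, this is an integer. We put $\langle w,f\rangle=0$ if the dimension vectors of $w$ and $f$ differ.

We say that $f$ has \textbf{leading word} $w$ if $\langle w,f\rangle\ne0$ and $\langle u,f\rangle=0$ for all $u<w$. If moreover $\langle w,f\rangle=1$, we call $f$ \textbf{monic}. For a set $S$ of positions in $w$, let $w_S$ be the subword occupying these positions.

\begin{lem}\label{lem_mult}
For $f\in\HH_d$ and $h\in\HH_e$, we have
$$
\langle w,f*h\rangle=\sum_S\varepsilon(S)\,\langle w_S,f\rangle\,\langle w_{S^c},h\rangle,\qquad
\varepsilon(S)=\prod_{r\notin S,\ s\in S,\ r<s}(-1)^{\chi_{i_ri_s}}.
$$
\end{lem}

\begin{proof}
Insert \eqref{eq_shuffle} into \eqref{eq_exp} and consider the summand with $X'=\{z_s\mid s\in S\}$. The factors which involve one variable of $X'$ and one of $X''$ cancel up to the sign $\varepsilon(S)$. What remains is the product of the series \eqref{eq_exp} for $f$ and for $h$, in disjoint sets of variables.
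\end{proof}

\begin{lem}\label{lem_lead}
The map $w\mapsto\lambda(w)$ is a bijection from admissible words to weights. Good words correspond to weights with non-negative parts. For admissible $w$, the element $c_w$ is monic with leading word $w$.
\end{lem}

\begin{proof}
We define a word $w(\lambda)$ by recursion on the size of $\lambda$. Choose the color $i$ for which the letter $(i,\lambda_1^i)$ is smallest. Let $\lambda'$ arise from $\lambda$ by deleting the part $\lambda_1^i$ and adding $\chi_{ij}$ to every remaining part of color $j$. Put $w(\lambda)=(i,\lambda^i_1)\,w(\lambda')$. By induction, $\lambda(w(\lambda))=\lambda$.

For a word $w$, the conditions \eqref{eq_adm} with $r=1$ say that its first letter is the smallest of the letters $(i_s,\lambda_s(w))$. By (O1), this means that $w$ and $w(\lambda(w))$ have the same first letter. In that case, the rest of $w$ has the weight $\lambda(w)'$. By induction, $w$ is admissible if and only if $w=w(\lambda(w))$. This gives the bijection, and the second assertion follows from (O2).

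Now consider \eqref{eq_exp} for $f=c_\lambda$, with $z_1$ of some color $j$. The top class $c_{j,d_j}$ is $z_1$ times the top class of the other variables of color $j$, and each $c_{j,r}$ with $r<d_j$ specializes at $z_1=0$ to the corresponding class of the other variables. So the lowest power of $z_1$ in \eqref{eq_exp} has exponent $\lambda^j_1$. By (O1), $\langle u,c_\lambda\rangle=0$ whenever the first letter of $u$ is smaller than $(i,\lambda_1^i)$. For $j=i$, the factors $(z_s-z_1)^{\chi_{ii_s}}$ contribute $z_s^{\chi_{ii_s}}$ to the coefficient of this lowest power. That coefficient is therefore the series \eqref{eq_exp} for $c_{\lambda'}$. Thus $\langle(i,\lambda_1^i)\,u',c_\lambda\rangle=\langle u',c_{\lambda'}\rangle$ for all $u'$, and the last assertion follows by induction.
\end{proof}

\begin{cor}\label{cor_tri}
Every non-zero element of $\HH_d\otimes\Q$ has a leading word, and this word is good. If, for every good word $w$, we choose a homogeneous monic element of $\HH$ with leading word $w$, then these elements form a $\Z$-basis of $\HH$.
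\end{cor}

\begin{proof}
The $c_w$ with $w$ good form a $\Z$-basis. The leading word of a linear combination of them is the smallest $w$ that occurs, and it appears with the coefficient of $c_w$. So in each dimension vector and degree, the chosen elements are related to the $c_w$ by a finite unitriangular integer matrix.
\end{proof}

\subsection{Leading words of divided monomials}

\begin{proof}[Proof of Theorem \ref{thm_free}]
Order the generating words $\ell$ and $\ell\ell$ according to the order $\prec$ on the underlying Lyndon words $\ell$, placing $\ell\ell$ before $\ell$. Consider a divided monomial $F$ with exponents $a_v$, where $a_v=0$ if $v$ is not generating. Put $b_\ell=a_\ell+2a_{\ell\ell}$, and let $w_F$ be the word with Lyndon factorization $\prod_\ell\ell^{b_\ell}$. We claim that $F$ is monic with leading word $w_F$.

Write $(\prod_v a_v!)\,F=c_{v_1}*\cdots*c_{v_t}$. By Lemma \ref{lem_mult}, its coefficient at a word $u$ is
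$$
\sum\pm\langle u_{S_1},c_{v_1}\rangle\cdots\langle u_{S_t},c_{v_t}\rangle,
$$
the sum ranging over the decompositions $S_1\sqcup\cdots\sqcup S_t$ of the set of positions. If a summand is non-zero, then $u_{S_r}\ge v_r$ for all $r$, by Lemma \ref{lem_lead}. Let $u'$ be the word with $u'_{S_r}=v_r$ for all $r$. Looking at the first position where $u$ and $u'$ differ, we see that $u\ge u'$. Moreover, $u'$ is a shuffle of the Lyndon factors of $w_F$, so $u'\ge w_F$ by Theorem \ref{thm_radford}. Hence the coefficient vanishes for $u<w_F$.

For $u=w_F$, the same theorem shows that only the shuffles which permute equal Lyndon factors as blocks contribute, each with a sign. Moving a block $\ell$ past an equal one gives $+1$ if $\ell$ is even and $-1$ if $\ell$ is odd. The coefficient is thus a product over the Lyndon words $\ell$. An even $\ell$ contributes $a_\ell!$. For an odd $\ell$, put $a=a_{\ell\ell}$. We have to distribute $b_\ell\in\{2a,2a+1\}$ consecutive blocks into $a$ labeled pairs and at most one singleton, each distribution being counted with the sign of the resulting permutation. Forgetting the labels gives a factor $a!$. The singleton, if there is one, has $2a+1$ possible places, with alternating signs that add up to $1$. The partner of the first remaining block has $2a-1$ possible places, again with alternating signs that add up to $1$, and so on. So $\ell$ contributes $a_{\ell\ell}!$. The coefficient at $w_F$ is therefore $\prod_va_v!$, which proves the claim.

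By Corollary \ref{cor_tri}, the word $w_F$ is good, and it remains to show that $F\mapsto w_F$ is a bijection onto the good words. It is injective, because $w_F$ determines the $b_\ell$, and $a_\ell\le1$ for odd $\ell$. Let $w=\prod\ell^{b_\ell}$ be good. Each factor $\ell$ is admissible, and its first letter is at least the first letter of $w$. So $\ell$ is good by (O2). For the same reason, $\ell\ell$ is good if $b_\ell\ge2$. Hence $w=w_F$, where $a_\ell=b_\ell$ for even $\ell$, while $a_{\ell\ell}$ and $a_\ell$ are the quotient and the remainder of $b_\ell$ modulo $2$ for odd $\ell$.
\end{proof}

In characteristic $p$, the divided power algebra on $f$ is the tensor product of the truncated polynomial rings on $f,\gamma_p(f),\gamma_{p^2}(f),\ldots$. We obtain:

\begin{cor}
The algebra $\HH\otimes\F_p$ is a tensor product, with signs, of exterior algebras on the odd generators $c_v$ and of algebras $\F_p[y]/(y^p)$, where $y=\gamma_{p^a}(c_v)$ for $v$ even and $a\ge0$.
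\end{cor}

The generators depend on the order of the letters, but the following quotient does not. For $d\ne0$, let $P_d=\sum_{0\ne e\ne d}\HH_e*\HH_{d-e}$. By the projection formula, it is an ideal of $\HH_d$ for the cup product. Put
$$
D_d=(P_d\otimes\Q)\cap\HH_d\qquad\text{and}\qquad V_d=\HH_d/D_d.
$$

\begin{cor}\label{cor_V}
The $c_v$ for the generating words $v$ of dimension vector $d$ form a basis of $V_d$. The group $D_d/P_d$ is the direct sum of groups of order $p$ generated by the $\gamma_{p^a}(c_v)$, where $p$ is a prime, $a\ge1$, and $v$ is an even generating word of dimension vector $d/p^a$.
\end{cor}

\begin{proof}
The group $P_d$ is spanned by the divided monomials in which at least two distinct generators occur and by the elements $\binom{b}{r}\gamma_b(c_v)$ with $0<r<b$. For fixed $b\ge2$, the greatest common divisor of these binomial coefficients is $p$ if $b$ is a power of a prime $p$, and $1$ otherwise.
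\end{proof}

\begin{ex*}[continued]
The five words listed above have the Chern monomials $1$, $c_1$, $c_1^2$, $c_2$ and $c_1c_2$. Let $1_d$ be the unit of $\HH_d$. The words $(0)$, $(0,-1)$ and $(0,0)$ give the generators $1_1$, $1_2$ and $c_1\in\HH_2$. The divided monomials with leading words $(0,-1,0)$ and $(0,0,0)$ are
$$
1_2*1_1=c_1^2-3c_2\qquad\text{and}\qquad c_1*1_1=c_1c_2-9c_3.
$$
\end{ex*}

\section{Integral Chow rings}

\subsection{A Fock space structure}

\begin{thm}\label{thm_fock}
The kernel of $j^*:\HH\to\cA$ is $\sum_{e\ne0}\HH*(\eu_e\HH_e)$. The quotient $\cA=\bigoplus_dH^*(\Hilb_{d,n};\Z)$ is the free divided power algebra on the $c_v$, where $v$ ranges over the bounded generating words.
\end{thm}

\begin{proof}
Put $J=\sum_{e\ne0}\HH*(\eu_e\HH_e)$. By Theorem \ref{thm_known}, the kernel of $j^*$ is $(J\otimes\Q)\cap\HH$.

If $\langle u,\eu_e\,h\rangle\ne0$ and $(i,k)$ is the first letter of $u$, then $k\ge n_i$, because the series \eqref{eq_exp} contains no lower power of $z_1$. With Lemma \ref{lem_mult}, this gives
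\begin{equation}\label{eq_van}
\langle u,J\rangle=0\qquad\text{for every bounded word } u.
\end{equation}

Let $v$ be a generating word of dimension vector $e$ which is not bounded. Its first letter $(i,k)$ is its largest, so $k\ge n_i$ by (O3). Now \eqref{eq_adm} for $r=1$ and (O3) show that all parts of $\lambda(v)$ of color $j$ are at least $n_j$. Hence $c_v=\eu_e\,h$ for some $h\in\HH_e$, and $\gamma_a(c_v)=\eu_{ae}\,\gamma_a(h)$. So $J$ contains every divided monomial $F$ for which $w_F$ is not bounded.

A non-zero linear combination of the other divided monomials of a fixed dimension vector has a bounded leading word. By \eqref{eq_van}, it does not lie in $J\otimes\Q$. By Theorem \ref{thm_free}, both $J$ and $(J\otimes\Q)\cap\HH$ are therefore spanned by the $F$ with $w_F$ not bounded. Both assertions follow.
\end{proof}

The coefficients $\langle u,-\rangle$ also describe the cup product.

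\begin{cor}\label{cor_ring}
Let $w$ range over the bounded good words of dimension vector $d$. The $c_w$ form a basis of $\cA_d$, and the forms $\langle w,-\rangle$ are a basis of $\Hom(\cA_d,\Z)$. In particular, a polynomial $f$ in the Chern classes of the universal bundles vanishes on $\Hilb_{d,n}$ if and only if all $\langle w,f\rangle$ vanish.
\end{cor}

\begin{proof}
Apply Corollary \ref{cor_tri}, choosing $c_w$ for bounded $w$ and the divided monomial otherwise. This gives the first basis. The forms descend to $\cA_d$ by \eqref{eq_van}, and the matrix $\langle w,c_{w'}\rangle$ is unitriangular.
\end{proof}

For the $m$-loop quiver, a good word is bounded if and only if $\lambda_s<(m-1)(s-1)+n$ for all $s$. The $c_w$ are then precisely the basis of \cite{Fra16}.

\begin{ex*}[continued]
The class $c_3$ vanishes on $\Hilb_{3,1}$, so the Fock basis of $\cA_3$ is $1$, $c_1$, $c_2$, $c_1^2-3c_2$, $c_1c_2$. The ring is $\Z[c_1,c_2]/(c_1^3-4c_1c_2,\ c_1^2c_2,\ c_2^2)$.
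\end{ex*}

\subsection{Simple representations}

\begin{prop}\label{prop_simple}
The quotient of $A^*_{G_d}(R_d^{\simp})$ by its torsion subgroup is $V_d$. The torsion subgroup is a quotient of $D_d/P_d$; in particular, it vanishes if $d$ is indivisible. In degrees less than $-(1-1/p)\,\chi(d,d)$, its $p$-part equals that of $D_d/P_d$.
\end{prop}

\begin{proof}
Let $K_d$ be the kernel of the surjection $\HH_d\to A^*_{G_d}(R^{\simp}_d)$. It contains $P_d$. It is generated by the classes of subvarieties $Z$ of finite-dimensional approximations of $[R_d/G_d]$ which lie in the non-simple locus. Let $E$ be the tautological representation over the function field $L$ of such a $Z$.

Suppose that $E$ acquires a proper non-zero subrepresentation over an extension of $L$ of degree $r$. This defines a subvariety of the relative Grassmannian of subrepresentations which maps onto $Z$ with a degree dividing $r$. So $r[Z]\in P_d$.

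If $E$ is not simple over $L$, we can take $r=1$. Otherwise, $E\otimes\bar L$ is a direct sum of $r\ge2$ simple representations. They are Galois conjugate, so each has dimension vector $d/r$. A maximal subfield $L'$ of the division algebra $\End(E)$ has degree $r$ over $L$, and $E\otimes L'$ is decomposable because $L'\otimes_LL'$ has non-trivial idempotents. So again $r[Z]\in P_d$. This proves $P_d\subseteq K_d\subseteq D_d$, and the first two assertions follow with Corollary \ref{cor_V}.

If $p$ divides $r$, then $Z$ lies over the closure of $G_d\cdot(R_{d/p})^p$. This set has dimension at most $\dim G_d-p\,\chi(d/p,d/p)$, whereas $\dim R_d=\dim G_d-\chi(d,d)$. So $Z$ has codimension at least $-(1-1/p)\chi(d,d)$. In smaller degrees, $K_d/P_d$ is therefore generated by elements of order prime to $p$.
\end{proof}

For instance, take the $m$-loop quiver with $m\ge3$ odd, and $d=p$. The class $\gamma_p(1_1)=\prod_{r<s}(x_s-x_r)^{m-1}$ has half the degree in the bound. So it has order exactly $p$ in the Chow ring of the stack of simple representations.

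\subsection{Two examples}

For the quiver with one vertex and $m\le 1$ loops, let $\psi_k=x^k\in\HH_1$. If $m=0$, good words are strictly increasing. So the generating words are the single letters, and they are odd. Hence $\cA$, the sum of the integral cohomology groups of the Grassmannians of $\C^n$, is the exterior algebra on $\psi_0,\ldots,\psi_{n-1}$.

If $m=1$, good words are weakly increasing, and the generating words are again the single letters, which are now even. So $\cA$ is the divided power algebra on $\psi_0,\ldots,\psi_{n-1}$. For $n\ge1$, it is not finitely generated, although $\cA\otimes\Q$ is the polynomial ring found in \cite{Fra16}.

\section{Integral intersection cohomology}

In this section, $\fM$ is one of the following smooth irreducible stacks.
\begin{itemize}
\item[(Q)] The stack of semi-stable representations of dimension vector $d$ of an arbitrary quiver, for a slope function such that $\chi$ is symmetric on the dimension vectors of the same slope as $d$. We put $g=\gcd(d_i\mid i\in I)$.
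\item[(C)] The stack of semi-stable vector bundles of fixed rank and degree on a smooth projective curve. We let $g$ be the greatest common divisor of the rank and the degree.
\end{itemize}
Case (Q) includes $[R_d/G_d]$ for a symmetric quiver. In both cases, the semi-stable objects of the given slope form a hereditary abelian category on which the Euler form $\chi$ is symmetric. Let $M$ be the coarse moduli space. We assume that its stable locus $M^{\st}$ is non-empty. Then $\delta:=\dim M=1-\chi(E,E)$ for any object $E$ of $\fM$.

For a coefficient ring $\Lambda$, let $\cI_\Lambda$ be the intermediate extension of $\Lambda_{M^{\st}}[\delta]$ for the middle perversity (cf.\ \cite[2.1, 3.3]{BBD}). The intersection cohomology is $\IH^l(M;\Lambda)=H^{l-\delta}(M,\cI_\Lambda)$.

\begin{thm}\label{thm_IH}
Let $\Lambda=\Z[1/g]$. Then $\IH^l(M;\Lambda)$ is a direct summand of $H^l(\fM;\Lambda)$, and it is a free $\Lambda$-module. In case (Q), it vanishes for odd $l$. For every prime $p$ which does not divide $g$, we have
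$$
\dim\IH^l(M;\F_p)=\dim\IH^l(M;\Q).
$$
\end{thm}

\subsection{Smooth models}

For a large integer $n$, let $\cV$ be the vector bundle on $\fM$ whose fiber $\cV(E)$ is $\bigoplus_iE_i^n$ in case (Q), and $H^0(E(nx))$ in case (C), where $x$ is a fixed point of the curve. Denote its rank by $\rho+1$. Let $X$ be the open substack of $\cV$ of all pairs $(E,s)$ such that $s$ does not lie in $\cV(E')$ for any proper subobject $E'$ of the same slope (including $E'=0$). Then $X$ is a smooth variety of dimension $\delta+\rho$, and the map $\pi:X\to M$ is projective and a $\mathbb{P}^\rho$-fibration over $M^{\st}$ (see \cite{ER} for quivers and \cite{MoR} for curves). For the trivial slope function, $X$ is a non-commutative Hilbert scheme.

The subobjects $E'$ form a bounded family, and the codimension of $\cV(E')$ in $\cV(E)$ tends to infinity with $n$. Hence so does the codimension of the complement of $X$ in $\cV$, and
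\begin{equation}\label{eq_approx}
H^l(\fM)\cong H^l(X)\qquad\text{for } n\gg l.
\end{equation}

There is a line bundle on $\fM$ on which the scalar automorphisms act with weight $g$. It is a product of powers of the $\det E_i$ in case (Q), and of $\det E_x$ and $\det R\Gamma(E)$ in case (C). Let $\sigma$ be its first Chern class. On a fiber of $\pi$ over $M^{\st}$, it restricts to $\pm g$ times the hyperplane class.

Choose a Whitney stratification of $M-M^{\st}$ which is adapted to $\pi$ and refines the stratification by the classes and multiplicities of the stable summands. We include the short proof of the following estimate.

\begin{lem}[{cf.\ \cite{MeR, MoR}}]\label{lem_small}
If $y$ is a point of a stratum $S\subseteq M-M^{\st}$, then $2\dim\pi^{-1}(y)+\dim S<\delta+2\rho$.
\end{lem}

\begin{proof}
Let $E_1,\ldots,E_t$ be the stable summands of $y$, repeated according to their multiplicities. We have $t\ge2$. Put $q_a=1-\chi(E_a,E_a)=\dim\Ext^1(E_a,E_a)$. Then $\dim S\le\sum_aq_a$.

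The stack of filtered objects with the factors $E_a$ in a given order is an iterated vector bundle stack over $(B\mathbb{G}_m)^t$. As $\chi$ is symmetric, it has dimension $-t-\sum_{a<b}\chi(E_a,E_b)$ for every order. These stacks map representably to the fiber of $\fM\to M$ over $y$, and together they cover it. Therefore
$$
2\dim\pi^{-1}(y)\le2(\rho+1)-2t-2\sum_{a<b}\chi(E_a,E_b).
$$
Now $2\sum_{a<b}\chi(E_a,E_b)=(1-\delta)-\sum_a(1-q_a)$. So the right-hand side equals $\delta+2\rho+1-t-\sum_aq_a$, and the lemma follows.
\end{proof}

\subsection{Splitting off the intersection complex}

\begin{prop}\label{prop_split}
Let $\Lambda=\Z[1/g]$. There is a morphism $\alpha:\cI_\Lambda\to R\pi_*\Lambda_X[\delta]$ such that $\alpha,\sigma\alpha,\ldots,\sigma^\rho\alpha$ induce a decomposition
$$
R\pi_*\Lambda_X[\delta]\ \cong\ \bigoplus_{k=0}^\rho\cI_\Lambda[-2k]\ \oplus\ \cC',
$$
where $\cC'$ is supported on $M-M^{\st}$. If $p\nmid g$, then $\cI_\Lambda\otimes^L\F_p\cong\cI_{\F_p}$.
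\end{prop}

\begin{proof}
Say that a constructible complex $K$ on $M$ has property $(-)$ if $\mathcal H^l(i_S^*K)=0$ for all $l\ge-\dim S$ and all strata $S\subseteq M-M^{\st}$. Say that it has property $(+)$ if $\mathcal H^l(i_S^!K)=0$ for all $l\le-\dim S$ and all these strata. The complex $\cI=\cI_\Lambda$ is the unique extension of $\Lambda_{M^{\st}}[\delta]$ with both properties. Let $i$ be the inclusion of $M-M^{\st}$. If $K$ has $(-)$ and $K'$ has $(+)$, then $i^*K$ lies in perverse degrees $\le-1$ and $i^!K'$ in perverse degrees $\ge1$. So $\Hom(i^*K,i^!K'[k])=0$ for $k=0,1$, and the localization triangle gives
\begin{equation}\label{eq_ext}
\Hom(K,K')\cong\Hom(K|_{M^{\st}},K'|_{M^{\st}}).
\end{equation}

Put $\cC=R\pi_*\Lambda_X[\delta]$. Let $S$ be a stratum of dimension $s$, and let $\phi$ be the maximal dimension of a fiber over $S$. The stalks of $\cC[2\rho]$ on $S$ lie in degrees at most $2\phi-\delta-2\rho$, which is less than $-s$ by Lemma \ref{lem_small}. So $\cC[2\rho]$ has $(-)$. As $X$ is smooth, $i_S^!\cC$ is the direct image of $\omega_{\pi^{-1}(S)}[-\delta-2\rho]$, where $\omega$ denotes the dualizing complex. It lies in degrees at least $\delta+2\rho-2(s+\phi)$, which is greater than $-s$. So $\cC$ has $(+)$.

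By \eqref{eq_ext}, the pull-back and the integration along the fibers over $M^{\st}$ extend to morphisms
$$
\alpha:\cI\to\cC\qquad\text{and}\qquad\beta:\cC[2\rho]\to\cI.
$$
For $0\le k,k'\le\rho$, consider $\sigma^k\alpha:\cI[-2k]\to\cC$ and $\beta\sigma^{\rho-k'}:\cC\to\cI[-2k']$. Their composition vanishes for $k<k'$, as a perverse sheaf has no negative self-extensions. For $k=k'$, it lies in $\End(\cI)$, which equals $\Lambda$ by \eqref{eq_ext}. It can be computed on one fiber, where it is
$$
\int_{\mathbb{P}^\rho}\sigma^\rho=\pm g^\rho.
$$
This is a unit. So the matrix of all compositions is triangular with invertible diagonal, and $\bigoplus_k\sigma^k\alpha$ is a split monomorphism. Over $M^{\st}$, it is an isomorphism, because the powers of $\sigma$ form a basis of $H^*(\mathbb{P}^\rho;\Lambda)$. This gives the decomposition.

Finally, $\cI\otimes^L\F_p$ is a direct summand of both $R\pi_*\F_p[\delta]$ and $R\pi_*\F_p[\delta+2\rho]$. The estimates above do not depend on the coefficients. So it has both properties $(+)$ and $(-)$, and it equals $\cI_{\F_p}$.
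\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_IH}]
By Proposition \ref{prop_split} and \eqref{eq_approx}, the group $\IH^l(M;\Lambda)$ is a direct summand of $H^l(\fM;\Lambda)$. We recall why $H^*(\fM)$ is torsion-free.

In case (C), Atiyah and Bott show that the stack of all bundles has torsion-free cohomology and that the Harder--Narasimhan stratification is perfect over every prime field \cite[Thms.\ 2.15 and 7.14]{AB}. The resulting recursion shows that the Betti numbers of $\fM$ do not depend on the field, so there is no torsion.

In case (Q), we use the Harder--Narasimhan stratification of $R_d$ \cite{Rei03}. The torus which scales the subquotients of the filtration acts on the normal bundle of a stratum through the primitive characters $t_b/t_a$ with $a\ne b$. By the criterion \cite[Prop.\ 13.4]{AB}, the stratification is perfect over every $\F_p$. So $H^*(\fM;\F_p)$ is a quotient of $H^*(BG_d;\F_p)$, and it vanishes in odd degrees. Hence $H^*(\fM)$ is torsion-free and concentrated in even degrees.

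It follows that $\IH^l(M;\Lambda)$ is free. The last assertion follows from $\cI_\Lambda\otimes^L\F_p\cong\cI_{\F_p}$ and the universal coefficient theorem.
\end{proof}

\subsection{The generators of the CoHa}

We return to a symmetric quiver and $\fM=[R_d/G_d]$. The class $\sigma$ is an element of degree one of $\HH_d$, and it acts on $V_d$ by the cup product. If there is no simple representation of dimension vector $d$, then $V_d=0$ by Proposition \ref{prop_simple}. Otherwise:

\begin{thm}\label{thm_integrality}
Let $\Lambda=\Z[1/g]$, where $g=\gcd(d_i\mid i\in I)$. There is an isomorphism of graded $\Lambda[\sigma]$-modules
$$
\IH^{2*}(M_d;\Lambda)\otimes_\Lambda\Lambda[\sigma]\ \xrightarrow{\ \cong\ }\ V_d\otimes\Lambda.
$$
\end{thm}

\begin{proof}
We first show that a class $f\in\HH_d$ which vanishes in $H^*_{G_d}(R_d^{\simp};\Q)$ lies in $D_d$. We work on a finite-dimensional approximation of the quotient stack. The class $f$ comes from the Borel--Moore homology of the non-simple locus. As $H^*_{G_d}(R_d;\Q)$ is pure and morphisms of mixed Hodge structures are strict, it comes from the part of lowest weight. A proper surjective morphism induces a surjection on the lowest weight parts of rational Borel--Moore homology (cf.\ \cite[\S7]{Jan}). We apply this to the map from the disjoint union of the varieties of representations with a proper non-zero subrepresentation. The push-forwards from these varieties are the CoHa-products, so $f\in P_d\otimes\Q$.

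Fix $l_0\ge2\delta$, and note that $\IH^l(M_d;\Lambda)=0$ for $l>2\delta$. Choose $n$ so large that, in all degrees $l\le l_0$, we have \eqref{eq_approx} and also $H^l_{G_d}(R_d^{\simp})\cong H^l(\pi^{-1}(M_d^{\st}))$. Then $\alpha$ maps $\IH^*(M_d;\Lambda)$ to $\HH_d\otimes\Lambda$ and induces a $\Lambda[\sigma]$-linear map
$$
\Phi:\IH^{*}(M_d;\Lambda)\otimes\Lambda[\sigma]\to V_d\otimes\Lambda.
$$
The cohomology classes of the summand $\cC'$ in Proposition \ref{prop_split} vanish on $\pi^{-1}(M_d^{\st})$. In cohomological degrees at most $l_0$, they therefore lie in $D_d\otimes\Lambda$. So $\Phi$ is onto in these degrees.

As $l_0$ was arbitrary, $(V_d/\sigma V_d)\otimes\Lambda$ vanishes in cohomological degrees above $2\delta$. Hence $\Phi$ is onto in all degrees. Its source and target are free, by Theorem \ref{thm_IH} and Corollary \ref{cor_V}. The Hilbert series of a free super-commutative algebra determines that of its generators. So Theorems \ref{thm_DM} and \ref{thm_free} show that source and target have the same rank in each degree, and $\Phi$ is an isomorphism.
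\end{proof}

\begin{ex*}[continued]
For $m=2$ and $d=3$, the group $V_3$ is generated by $c_1$ in degree one and by $c_2$ in degree two. We may take $\sigma=c_1$, and the relation $1_2*1_1=0$ in $V_3$ reads $\sigma c_1=3c_2$. So $V_3/\sigma V_3$ has $3$-torsion, and $V_3$ is not free over $\Z[\sigma]$.
\end{ex*}

\begin{rem*}
No prime factor of $g$ can be spared in Theorem \ref{thm_IH}. Take the $m$-loop quiver with $m\ge4$, and let $d=g\ge2$. The non-simple locus has codimension at least $(m-1)(d-1)\ge3$ in $R_d$, and at least $2(m-1)(d-1)-1\ge5$ in $M_d$. As $\mathrm{PGl}_d$ acts freely on $R_d^{\simp}$, we obtain
$$
\IH^3(M_d;\Z)=H^3(M_d^{\st};\Z)=H^3(B\mathrm{PGl}_d;\Z)=\Z/d.
$$
\end{rem*}

\end{document}
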